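\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\smin}{s_{\min}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\sa}{\mathsf a}
\newcommand{\sfb}{\mathsf b}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

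\begin{document}

\title{Optimal invertibility of sparse non-Hermitian matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60B20, 46B09.}
\keywords{Sparse random matrices, smallest singular value, condition number, universality, small ball probability.}

\begin{abstract}
We prove that an $n\times n$ random matrix with independent entries of sparsity $p\ge C\log n/n$ satisfies $\P(\smin\le\eps\sqrt{p/n})\le C\eps+e^{-cnp}$. Two moments suffice, and a deterministic shift of suitably bounded Hilbert--Schmidt norm is allowed. This removes the subpolynomial loss, the fourth moment assumption and the hypothesis on the spectral norm from a theorem of Basak and Rudelson. For a class of i.i.d.\ models which includes Bernoulli matrices and directed Erd\H{o}s--R\'enyi graphs, we treat every $p\le1/2$. When no row or column vanishes, we obtain the lower tail with the sharp constant in front of $\eps$. We also show that, with $\sigma^2$ the variance of an entry, $\P(\smin>t\sigma/\sqrt n)=\exp(-2ne^{-np}-t-t^2/2)+o(1)$ uniformly in $p$ and $t$. In particular, Edelman's law holds exactly when $np-\log n\to\infty$.
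\end{abstract}

\maketitle

\section{Introduction}

This paper determines the order of the smallest singular value of a sparse random matrix and, for identically distributed entries, its limiting law down to the threshold of invertibility.

For a real $n\times n$ matrix $A$, let $s_{\max}(A)$ and $\smin(A)$ be the largest and the smallest Euclidean length of $Ax$ over unit vectors $x$. Their ratio is the \emph{condition number}, which von Neumann and his collaborators predicted to be of order $n$ for a random matrix. For a $k\times k$ matrix $\Gamma_0$ with independent standard Gaussian entries, Edelman \cite{E} proved that
\begin{equation}\label{eq:edelman}
\lim_{k\to\infty}\P\big(\sqrt k\,\smin(\Gamma_0)>t\big)=e^{-t-t^2/2},\qquad t\ge0 .
\end{equation}
Rudelson and Vershynin \cite{RV} obtained $\P(\smin(A)\le\eps/\sqrt n)\le C\eps+e^{-cn}$ for i.i.d.\ sub-Gaussian entries. This was extended to heavy-tailed and inhomogeneous entries in \cite{ReT,L,LTV}. Tao and Vu \cite{TV} showed that \eqref{eq:edelman} is universal. Sah, Sahasrabudhe and Sawhney \cite{SSS} replaced $C$ by $1+o(1)$, which is the asymptotic form of a conjecture of Spielman and Teng; see also \cite{HC} for sign matrices.

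These results concern dense matrices. The usual sparse model has entries $\delta_{ij}\xi_{ij}$, where the $\delta_{ij}$ are Bernoulli$(p)$, the $\xi_{ij}$ are copies of a random variable $\xi$, and all are independent. Let $\bar A$ be such a matrix with its diagonal erased, and let $D$ be a real diagonal matrix with $\|D\|\le R\sqrt{np}$. For centered $\xi$ with unit variance and finite fourth moment, and for $np\ge C\log n$, Basak and Rudelson \cite[Theorem 1.1]{BR} proved
\begin{equation}\label{eq:BR}
\P\Big(\smin(\bar A+D)\le c\,\eps\exp\Big(-C\frac{\log(1/p)}{\log(np)}\Big)\sqrt{\frac pn},\ \ \|\bar A\|\le K\sqrt{np}\Big)\le\eps+e^{-cnp}.
\end{equation}
The exponential factor stays bounded below only when $np$ is at least a power of $n$. For $np$ of order $\log n$ it is $n^{-C/\log\log n}$. In \cite{BR2} the same authors treated Bernoulli matrices down to $np=\log(1/p)$, on the event that no row or column vanishes, with the same factor. The singularity probability of Bernoulli matrices was later found asymptotically in \cite{LT,H,JSS}, but these works do not identify the order of $\smin$ in the very sparse range. Che and Lopatto \cite{CL} proved universality of the law of $\smin$ when $np$ grows at least like a power of $n$. Alt and Timhadjelt \cite{AT} recently proved a local law and eigenvector delocalization for $np\ge(1+\delta)\log n$, at spectral scales polynomially larger than that of $\smin$. To our knowledge, the order of $\smin$ above the threshold was unknown for $p=n^{-1+o(1)}$, even for Bernoulli matrices.

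Our first result removes both the exponential factor and the norm event from \eqref{eq:BR}. Write $\cL(\zeta,t)=\sup_u\P(|\zeta-u|\le t)$ for the L\'evy concentration function.

\begin{thm}\label{thm:main}
Let $R\ge1$, $n\ge2$ and $p\in(0,1]$. Let $A=(a_{ij})$ be a real $n\times n$ random matrix with independent entries such that
\begin{equation}\label{eq:hyp}
\max_{i,j}\Var a_{ij}\le R^2p,\qquad \|\E A\|_{\HS}\le Rn\sqrt p,\qquad \max_{i\ne j}\cL(a_{ij},1/R)\le1-p/R .
\end{equation}
There are $c,C>0$, depending only on $R$, such that if $np\ge C\log n$, then for all $\eps\ge0$,
\begin{equation}\label{eq:main}
\P\Big(\smin(A)\le\eps\sqrt{p/n}\Big)\le C\eps+e^{-cnp}.
\end{equation}
\end{thm}

This is a sparse counterpart of the theorem of Livshyts, Tikhomirov and Vershynin \cite{LTV}. If $\xi$ is not constant, then $\cL(\xi,t)<1$ for small $t$, and $\cL(\delta_{ij}\xi,t)\le1-p(1-\cL(\xi,t))$. This gives the first assertion below. The second follows by adding \cite[Theorem 1.7]{BR}, which states that $\P(\|A\|\ge C\sqrt{np})\le e^{-cnp}$ for centered sub-Gaussian $\xi$ and $np\ge C\log n$.

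\begin{cor}\label{cor}
Let $A=(\delta_{ij}\xi_{ij})$, where $\xi$ is not constant and $\E\xi^2<\infty$. Let $D$ be any deterministic real matrix with $\|D\|_{\HS}\le Rn\sqrt p$. For $np\ge C\log n$, the bound \eqref{eq:main} holds for $A+D$ and for $\bar A+D$, with constants depending on $R$ and the law of $\xi$. If $\xi$ is centered and sub-Gaussian, then also
\[
\P\big(s_{\max}(A)/\smin(A)\ge Cn/\eps\big)\le\eps+e^{-cnp},\qquad\eps>0 .
\]
\end{cor}

Thus von Neumann's upper bound on the condition number holds for $np\ge C\log n$ with no loss. Without a shift, we can cover all sparse values of $p$, find the sharp constant, and compute the limit law.

\begin{thm}\label{thm:iid}
Let $\E\xi^2=1$, and assume that $\P(|\xi|\le t)\le C_\xi t^{\upsilon}$ for some $C_\xi,\upsilon>0$ and all $t>0$. Let $A=(\delta_{ij}\xi_{ij})$ with $0<p\le1/2$, or let $A$ be this matrix with its diagonal erased. Put $\sigma^2=p\,(1-p(\E\xi)^2)$, and let $\cZ$ be the event that $A$ has no zero row and no zero column.

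\noindent
{\rm(i)} For every $\delta>0$ there are $c>0$ and $n_0$, depending only on $\delta$ and the law of $\xi$, such that for all $n\ge n_0$, $p\le1/2$ and $\eps\ge0$,
\[
\P\Big(\cZ\cap\big\{\smin(A)\le\eps\sigma/\sqrt n\big\}\Big)\le(1+\delta)\eps+e^{-cnp}.
\]
{\rm(ii)} As $n\to\infty$,
\[
\sup_{0<p\le1/2}\ \sup_{t\ge0}\ \Big|\P\big(\smin(A)>t\sigma/\sqrt n\big)-\exp\big(-2ne^{-np}-t-t^2/2\big)\Big|\to0 .
\]
\end{thm}

The choice $\xi\equiv1$ gives Bernoulli matrices and adjacency matrices of directed Erd\H{o}s--R\'enyi graphs.

\begin{rmk}
Part (ii) shows that the scale $\sqrt{p/n}$ in \eqref{eq:main} is optimal, and that $1+\delta$ in part (i) cannot be replaced by a constant below one. A zero row shows that the term $e^{-cnp}$ in \eqref{eq:main} is optimal up to the value of $c$. We do not find the best $c$. For Bernoulli matrices and $\eps=0$, the results of \cite{LT,H,JSS} are in general more precise than ours. We do not treat complex shifts.
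\end{rmk}

\subsection*{Outline of the paper}
\begin{itemize}
\item Section \ref{sec:prelim} collects the tools and describes the proof of Theorem \ref{thm:main}.
\item Section \ref{sec:sparse} shows that almost null vectors are spread in a norm slightly weaker than the Euclidean one.
\item Section \ref{sec:arith} shows that they have no arithmetic structure.
\item Section \ref{sec:main} proves Theorem \ref{thm:main}.
\item Section \ref{sec:resolvent} bounds the resolvent in the i.i.d.\ case, down to the scale of $\smin$.
\item Section \ref{sec:iid} proves Theorem \ref{thm:iid}.
\end{itemize}

\section{Preliminaries and proof outline}\label{sec:prelim}

Assume \eqref{eq:hyp}, which is invariant under transposition. Put $d=np$ and $M=A/\sqrt d$. The event in \eqref{eq:main} becomes $\smin(M)\le\eps/n$, and
\[
\Var M_{ij}\le R^2/n,\qquad \E\|M\|_{\HS}^2\le2R^2n .
\]
The columns of $M$ are $X_1,\dots,X_n$. For a matrix $B$, the submatrix formed by the columns in $I$ is $B_I$, and $B_l$ is its $l$-th column. The matrix $M_{(J)}$ is obtained from $M$ by replacing the columns in $J$ by zero, and $M_{(j)}=M_{(\{j\})}$. Throughout, $|J|\le k$ for a fixed $k$. Constants $c,C$ may depend on $R$ and $k$ and may change from line to line.

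We write $|z|$ for the Euclidean norm, $z_1^*\ge\dots\ge z_n^*$ for the ordered values of $|z_i|$, and
\[
\|z\|_t=\Big(\frac1n\sum_i|z_i|^t\Big)^{1/t},\qquad\|z\|_\infty=z_1^*.
\]
Fix $r=1.99$, and let $q\in(2,2.1)$ be the conjugate exponent. The letters $g$ and $g_0$ denote an independent standard Gaussian vector and scalar. \emph{Dyadic} numbers are $1,2,4,\dots$. Singular vectors and kernel vectors are always chosen measurably.

\subsection{Characteristic functions}
For $i\ne j$, let $\bar a$ be the difference of two independent copies of $a_{ij}$. By \eqref{eq:hyp} and Chebyshev's inequality, $\P(1/R\le|\bar a|\le2R^2)\ge p/(2R)$. Let $\nu_{ij}$ be the law of $|\bar a|$ conditioned on this event, and set
\[
f_{ij}(t)=\int(1-\cos\omega t)\,d\nu_{ij}(\omega),\qquad f_{jj}=0,\qquad F_j(z)=\frac1n\sum_if_{ij}(z_i).
\]
The functions $\sqrt{f_{ij}}$ and $\sqrt{F_j}$ are even, and subadditive by Minkowski's inequality. For $i\ne j$,
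\begin{equation}\label{eq:f}
f_{ij}(t)\le2R^4t^2,\qquad f_{ij}(t)\ge\frac{t^2}{4R^2}\ \text{ if }|t|\le R^{-2},\qquad\E f_{ij}(tg_0)\ge c\min(1,t^2).
\end{equation}
Let $\phi_{ij}$ be the characteristic function of $M_{ij}$. Since $1-|\phi_{ij}(t)|^2\ge\frac p{2R}f_{ij}(t/\sqrt d)$,
\begin{equation}\label{eq:chi}
\big|\E e^{\ii\pr z{X_j}}\big|\le\chi_j(z):=\prod_i\frac{1+|\phi_{ij}(z_i)|}2\le\exp\Big(-\frac d{8R}F_j(z/\sqrt d)\Big).
\end{equation}
We pass from characteristic functions to small ball probabilities through the identity
\begin{equation}\label{eq:fourier}
e^{-|x|^2/2}=\E e^{\ii\pr gx}.
\end{equation}
If $\Phi\ge0$ is $L$-Lipschitz, Gaussian concentration gives $\P(\Phi(g)\le\E\Phi/2)\le e^{-(\E\Phi)^2/(8L^2)}$ and $(\E\Phi)^2\ge\E\Phi^2-L^2$. Hence
\begin{equation}\label{eq:conc}
\E e^{-\Phi(g)^2}\le C_L\exp\big(-c_L\,\E\Phi(g)^2\big).
\end{equation}

\begin{lem}\label{lem:smallball}
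Let $H$ be a deterministic $n\times n$ matrix with $\|H\|\le1$, and let $u\in\R^I$ with $|u|\le3\sqrt n$. Then
\[
\E e^{-|HM_Iu|^2/2}\le C\exp\Big(-cp\sum_{l\in I}\sum_{i\ne l}\min\big(1,u_l^2|He_i|^2/d\big)\Big).
\]
\end{lem}

\begin{proof}
By \eqref{eq:fourier} and \eqref{eq:chi}, the left side is at most $\E e^{-\Phi(g)^2}$, where
\[
\Phi(g)^2=\frac p{8R}\sum_{l\in I}\sum_if_{il}\big(u_l(H^Tg)_i/\sqrt d\big).
\]
By subadditivity and \eqref{eq:f}, the Lipschitz constant of $\Phi$ is at most $C|u|\sqrt{p/d}\le3C$. Apply \eqref{eq:conc} and the last inequality in \eqref{eq:f}.
\end{proof}

The next lemma replaces nets and needs no bound on the spectral norm. It is a volumetric form of Livshyts's random rounding with column-dependent mesh \cite{L}.

\begin{lem}\label{lem:volume}
Let $B=M_{(J)}^T$, $I\subset[n]$, $|I|=m\ge1$ and $\delta>0$. Let $\cV\subset\R^I$ be a random Borel set. Suppose that on an event $\mathcal A$ there is a point $z$ such that $z+w\in\cV$ for all $w\in[-\delta,\delta]^I$ with $|B_Iw|\le\delta\sqrt m$. Then
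\[
\P(\mathcal A)^2\le\delta^{-m}(3R^2n/m)^{m/2}\,\E\vol(\cV).
\]
\end{lem}

\begin{proof}
Put $\Pi=\prod_{l\in I}(1+|B_l|^2)$. If $w$ is uniform in the box with half-sides $\delta(1+|B_l|^2)^{-1/2}$, then $\E_w|B_Iw|^2\le m\delta^2/3$. So at least half of this box satisfies $|B_Iw|\le\delta\sqrt m$, and therefore $\mathbf 1_{\mathcal A}\le(\delta^{-m}\Pi^{1/2}\vol(\cV))^{1/2}$. The columns of $B$ are independent, so $\E\Pi\le(1+2R^2n/m)^m$ by the inequality of arithmetic and geometric means. Now use the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The resolvent}
For $K\ge1$ put $\eta=K/n$ and
\[
T=\eta(\eta^2+MM^T)^{-1/2},\qquad H_j=\eta(\eta^2+M_{(j)}M_{(j)}^T)^{-1/2},\qquad\sa_i=n(T^2)_{ii}.
\]
Let $\sfb$ be the vector defined like $\sa$ with $M^T$ in place of $M$. If $s_l$ are the singular values of $M$, then
\[
\|\sa\|_1=\|\sfb\|_1=N:=\sum_l\frac{\eta^2}{\eta^2+s_l^2}.
\]
The numbers $\sa_i,\sfb_j,N$ are nondecreasing in $K$ and at most $n$. Schur's complement formula gives
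\begin{equation}\label{eq:schur}
\sfb_j=\frac{K^2}{K^2/n+n|H_jX_j|^2}.
\end{equation}
Put $N_j=\tr H_j^2$. The matrix $M_{(j)}$ is singular, and $MM^T=M_{(j)}M_{(j)}^T+X_jX_j^T$. Therefore
\begin{equation}\label{eq:mono}
T^2\preceq H_j^2\preceq I,\qquad\max(1,N)\le N_j\le N+1,\qquad\|H_jM_{(j)}\|\le\eta .
\end{equation}
We write $\P_j$ and $\E_j$ for probability and expectation conditioned on $M_{(j)}$.

\subsection{Outline of the proof}
The distance method of \cite{RV} involves two vectors: the normal to $n-1$ columns, and a least singular vector. Each causes a loss if its Euclidean mass sits on few coordinates. This is the source of the extra factor in \eqref{eq:BR}.

We show that almost null vectors are spread in the norm $\|\cdot\|_r$, and that $\chi_j(z)$ decays like $\exp(-c\|z\|_r^2)$ on all of them. We then measure the two least singular vectors in the dual norm $\|\cdot\|_q$, and transpose $M$ if necessary. This removes the loss caused by the normal. In exchange, a coordinate of size $K$ of the singular vector receives the weight $K^q$. The resolvent shows that, on average over the coordinates, this costs a probability of order $\eps K^{-5/2}$, and the sum over $K$ converges.

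Several ingredients come from earlier work. Growth bounds for almost null vectors appear in \cite{BR,RT,LT}, and the better behavior of sparse matrices in $\ell_r$, $r<2$, was studied in \cite{GMM}. Section \ref{sec:arith} adapts the least common denominator argument of \cite{RV} in the randomized form of \cite{LTV}. Combining \eqref{eq:schur} with small ball estimates goes back to the Wegner estimates of \cite{ESY,CMS}. The reduction to a $k\times k$ matrix in Section \ref{sec:iid} is due to Tao and Vu \cite{TV}.

\section{Vectors close to sparse}\label{sec:sparse}

In this section and the next, $B=M_{(J)}^T$ and $d$ exceeds a large constant. Our goal here is to control $\|z\|_r$ by a typical coordinate of $z$.

\begin{prop}\label{prop:spread}
There are $\kappa,c,C>0$ such that, with probability at least $1-e^{-cd}$, every $z\in\R^n$ satisfies
\[
\|z\|_r\le C\big(\theta(z)+\|Bz\|_2+e^{-cd}\|z\|_\infty\big),\qquad\text{where }\theta(z):=z^*_{\lceil\kappa n\rceil}.
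\]
\end{prop}

\begin{proof}
\emph{Step 1: choice of a level.}
Fix $\beta\in(1/2,1/r)$. Given $z\ne0$, let $m$ maximize $m^\beta z_m^*$, and normalize so that $z_m^*=1$. Then $z_l^*\le(m/l)^\beta$ for all $l$, so $\|z\|_r\le C(m/n)^\beta$. The assertion follows if $m\ge\kappa n$, or if $m\le ne^{-c'd}$. It also follows if $|Bz|\ge\delta\sqrt m$, because $\beta>1/2$. Here $\delta,\kappa,c'$ are small constants chosen below. It remains to exclude vectors with
\begin{equation}\label{eq:badlevel}
ne^{-c'd}<m<\kappa n,\qquad|Bz|<\delta\sqrt m .
\end{equation}

\emph{Step 2: a projection.}
Hadamard's inequality gives $\E\det(I+B^TB)\le(1+2R^2)^n$. Hence, outside an event of probability $e^{-n}$, at most $n/4$ singular values of $B$ exceed a constant $C_1$. Assume that this holds.

Let $Q$ be a large integer and $\kappa\le1/(8Q)$. Let $S$ be the set of the $Qm$ largest coordinates of $z$, and let $I\subset S$ consist of those ranked $\lfloor m/2\rfloor+1,\dots,m$. Then $1\le|z_l|\le2$ for $l\in I$. Also $|z_{S^c}|^2\le CmQ^{1-2\beta}$, so we can choose $Q=Q(\delta)$ with $C_1|z_{S^c}|\le\delta\sqrt m$.

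Let $P$ be the orthogonal projection onto the orthogonal complement of the following vectors: $e_j$ for $j\in J$, the columns $B_l$ for $l\in S\setminus I$, and the $\lfloor n/4\rfloor$ leading left singular vectors of $B_{S^c}$. Then $\tr P\ge n/2$ and $\|PB_{S^c}\|\le C_1$. Thus \eqref{eq:badlevel} implies
\begin{equation}\label{eq:proj}
|PB_Iz_I|\le2\delta\sqrt m .
\end{equation}

\emph{Step 3: union bound.}
Fix $m,S,I$. Then $P$ is independent of $(M^T)_I$, and $PB_I=P(M^T)_I$. Put $\lambda^2=\min(d,n/m)$, and let $u\in\R^I$ satisfy $1/2\le|u_l|\le3$. Lemma \ref{lem:smallball}, applied to $M^T$ and $\lambda u$, gives
\[
\E e^{-\lambda^2|PB_Iu|^2/2}\le Ce^{-c_1m\lambda^2},
\]
where $c_1$ does not depend on $Q$. Choose $\delta\le1/2$ with $9\delta^2\le c_1$. By Markov's inequality, the set $\cV$ of such $u$ with $|PB_Iu|\le3\delta\sqrt m$ has expected volume at most $C5^me^{-c_1m\lambda^2/2}$.

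If \eqref{eq:proj} holds, then $z_I$ satisfies the hypothesis of Lemma \ref{lem:volume}. There are at most $(2en/m)^{Qm}$ pairs $(S,I)$. So the probability that some $z$ satisfies \eqref{eq:proj} at level $m$ is at most
\[
\exp\big(C_Q\,m\log(en/m)-\tfrac14c_1\min(md,n)\big).
\]
If $\kappa$ and $c'$ are small and $d$ is large, this is at most $\exp(-\frac18c_1\min(md,n))$ throughout the range in \eqref{eq:badlevel}. Summing over $m$ completes the proof.
\end{proof}

\section{Vectors with arithmetic structure}\label{sec:arith}

The following proposition is the only consequence of Sections \ref{sec:sparse} and \ref{sec:arith} that we use later.

\begin{prop}\label{prop:decay}
There are $c_0,c,C>0$ and an event $\cG_J$, determined by $M_{(J)}$ and of probability at least $1-e^{-cd}$, on which the following holds. For every $j$, and every $z$ with $\|z\|_\infty\le e^{c_0d}$ and $|M_{(J)}^Tz|\le4\sqrt n$,
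\[
\chi_j(z)\le Ce^{-c\|z\|_r^2}+e^{-cd}.
\]
\end{prop}

We derive it from a lower bound for $F_j$.

\begin{lem}\label{lem:lcd}
For every $C_2\ge1$ there are $c_2,c_3,\delta>0$ such that, for large $d$, the following holds with probability at least $1-e^{-n}$. If $\|z\|_1\le C_2\theta(z)$, $\theta(z)\le e^{c_3d}$ and $\|Bz\|_2\le\delta$, then
\[
\min_jF_j(z)\ge\min\big(c_2\theta(z)^2,\delta^2\big).
\]
\end{lem}

\begin{proof}
\emph{Step 1: a minimal counterexample.}
If $\|z\|_1\le C_2\theta(z)$, then at least $\kappa n/2$ coordinates have modulus in $[\theta(z),2C_2\theta(z)/\kappa]$. By \eqref{eq:f}, $F_j(z)\ge c_2\theta(z)^2$ for all $j$ whenever $\theta(z)\le\theta_0:=\kappa/(2C_2R^2)$. Take $\delta\le\theta_0$ and $c_3=\delta^2/(32R)$. The constants $c,C$ below do not depend on $\delta$.

Suppose that the assertion fails for $z$. Replace $z$ by its smallest positive multiple with $\theta(z)\ge\theta_0$ and $\min_jF_j(z)\le\delta^2$. Choose $\theta\in\{\theta_0,2\theta_0,4\theta_0,\dots\}$ with $\theta\le\theta(z)<2\theta$. By minimality,
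\[
F_j(tz)\ge\min(c_2t^2\theta^2,\delta^2)\qquad\text{for all $j$ and }|t|\le1 .
\]
If $\|w\|_\infty\le\delta$, subadditivity and \eqref{eq:f} show that $u=z+w$ lies in the deterministic set $\cU_\theta$ defined by
\begin{gather*}
\|u\|_1\le3C_2\theta,\qquad\min_jF_j(u)\le6R^4\delta^2,\\
F_j(tu)\ge\tfrac12\min(c_2t^2\theta^2,\delta^2)-2R^4t^2\delta^2\quad\text{for all $j$ and }|t|\le1 .
\end{gather*}
Hence $z$ satisfies the hypothesis of Lemma \ref{lem:volume} with $I=[n]$ and $\cV=\{u\in\cU_\theta:\|Bu\|_2\le2\delta\}$.

\emph{Step 2: small ball probability.}
Fix $u\in\cU_\theta$ and put $\lambda=1/(R^2\delta)$. Use \eqref{eq:fourier}, \eqref{eq:chi}, and the last condition above with $t=\lambda g_0/\sqrt d$. For each $j$ this gives
\[
\E e^{-\lambda^2\pr{X_j}u^2/2}\le\E\Big[e^{g_0^2/4}\big(e^{-c\theta^2g_0^2/\delta^2}+e^{-\delta^2d/(16R)}\big)\Big]+\P(|g_0|>\delta\sqrt d)\le\frac{C\delta}\theta .
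\]
The last step uses $\theta\le e^{c_3d}$ and that $d$ is large in terms of $\delta$. By independence of the columns and Markov's inequality,
\[
\P(\|Bu\|_2\le2\delta)\le e^{2n}(C\delta/\theta)^{n-|J|}.
\]

\emph{Step 3: volume.}
For $\omega\in[1/R,2R^2]$, integration over each period gives
\[
\int_\R\exp\big(-|t|/\theta-(1-\cos\omega t)/\delta^2\big)\,dt\le C\delta(\theta+1/\omega)\le C\delta\theta .
\]
By Jensen's inequality, the same bound holds with $f_{ij}(t)$, $i\ne j$, in place of $1-\cos\omega t$. The first two conditions defining $\cU_\theta$ now yield
\[
\vol(\cU_\theta)\le C^n\sum_j\prod_i\int_\R e^{-|t|/\theta-f_{ij}(t)/\delta^2}dt\le C^n\theta^n\delta^{n-1}.
\]
By Lemma \ref{lem:volume}, the squared probability of a counterexample with a given $\theta$ is at most $C^n\theta^{|J|}\delta^{n-|J|-1}$. Since $\theta\le e^n$, this is at most $e^{-4n}$ for small $\delta$. There are $O(n)$ values of $\theta$, and the lemma follows.
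\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:decay}]
Let $C,c$ be the constants of Proposition \ref{prop:spread}. Let $\cG_J$ be the intersection of its event with that of Lemma \ref{lem:lcd} for $C_2=2C$, and put $c_0=\min(c,c_3)$. The assertion is trivial if $\|z\|_r\le10C$. Otherwise Proposition \ref{prop:spread} gives $\|z\|_1\le\|z\|_r\le2C\theta(z)$. For large $d$, Lemma \ref{lem:lcd} applies to $z/\sqrt d$ and gives $dF_j(z/\sqrt d)\ge\min(c_2\theta(z)^2,\delta^2d)$. Now use \eqref{eq:chi}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Take $k=1$ and $d\ge C\log n$, with $C$ so large that $e^{-cd}$ absorbs the powers of $n$ occurring below. Write $\cG_j=\cG_{\{j\}}$. Let $\cG$ be the intersection of these events and of their analogues for $M^T$. Then $\P(\cG^c)\le e^{-cd}$.

Define $\gamma$ by $\frac{1+\gamma}2=\frac1r+\frac\gamma4$, so that $0<\gamma<1/48$. H\"older's inequality gives
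\begin{equation}\label{eq:holder}
\|z\|_r\ge\|z\|_2^{1+\gamma}\|z\|_4^{-\gamma}.
\end{equation}
Put $U_\sa=\|\sa\|_2/N$, $U_\sfb=\|\sfb\|_2/N$ and $U=\max(U_\sa,U_\sfb)$. The next lemma says that, when there are many small singular values, their singular vectors are unlikely to be localized.

\begin{lem}\label{lem:wegner}
For every $K\ge1$ we have $\E\big[N^4U;\ \{N\ge24\}\cap\cG\big]\le CK^4$.
\end{lem}

\begin{proof}
Let $0<t\le n$. By \eqref{eq:schur}, $\sfb_j\ge t$ implies $nt|H_jX_j|^2\le K^2$. So \eqref{eq:fourier} gives
\[
\P_j(\sfb_j\ge t)\le C\,\E_g\chi_j\big(\sqrt{nt}\,H_jg/K\big).
\]
If $|g|\le2\sqrt n$, the argument of $\chi_j$ satisfies the conditions of Proposition \ref{prop:decay}, by \eqref{eq:mono}. The complementary event has probability at most $e^{-cn}$. Integrating in $t$, we obtain on $\cG_j$
\[
\E_j\sfb_j^2\le CK^4\Psi_j+Cn^2e^{-cd},\qquad\Psi_j:=\E_g\|\sqrt nH_jg\|_r^{-4}.
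\]
Jensen's inequality gives $\Psi_j\ge n^{-2}$, so the last term can be absorbed in the first.

By Anderson's inequality \cite{A}, increasing the covariance of a centered Gaussian vector decreases the probability of every symmetric convex set. Hence $\Psi_j\le\Psi:=\E_g\|\sqrt nTg\|_r^{-4}$. Therefore $\E[\sfb_j^2/\Psi;\cG_j]\le CK^4$, and averaging over $j$ gives
\begin{equation}\label{eq:bpsi}
\E\big[N^2U_\sfb^2/\Psi;\ \cG\big]\le CK^4 .
\end{equation}

To bound $\Psi$, let $z=\sqrt nTg$. Then $\E_g\|z\|_4^4=3\|\sa\|_2^2$ and $\|z\|_2=|Tg|$. Since $0\preceq T\preceq I$, we have $\E_ge^{-u|Tg|^2}\le(1+2u)^{-N/2}$ for $u>0$. Integration against $u^{t-1}du$ gives $\E_g|Tg|^{-2t}\le CN^{-t}$ for $t=4(1+\gamma)$ and $N\ge24$. By \eqref{eq:holder} and the Cauchy--Schwarz inequality,
\[
\Psi\le\big(\E_g\|z\|_2^{-8(1+\gamma)}\big)^{1/2}\big(\E_g\|z\|_4^{8\gamma}\big)^{1/2}\le CN^{-2}U_\sa^{2\gamma}.
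\]
So \eqref{eq:bpsi} bounds the expectation of $N^4U_\sfb^2U_\sa^{-2\gamma}$ on $\{N\ge24\}\cap\cG$. The same holds with $\sa$ and $\sfb$ exchanged. One of these two random variables is at least $N^4U$, because $U\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By monotonicity we may assume that $e^{-c_0d/2}\le\eps\le1$.

\emph{Step 1: reduction to one column.}
Let $s=\smin(M)$, and choose $x,y$ with $|x|=|y|\ne0$, $Mx=sy$ and $M^Ty=sx$. By transposition, it suffices to bound the probability that $s\le\eps/n$ and $\|y\|_q\le\|x\|_q$. Assume that this happens, and normalize so that $\|x\|_q=1$. The coordinates below $1/2$ contribute at most $1/4$ to $\|x\|_q^q$. Hence
\begin{equation}\label{eq:levels}
1\le2\sum_{K\le2\sqrt n\text{ dyadic}}\frac{K^q}n\,\#\{j:K/2\le|x_j|<K\}.
\end{equation}
For each $j$ choose $v=v(M_{(j)})$ with $M_{(j)}^Tv=0$ and $\|v\|_r=1$. Let $K/2\le|x_j|<K$, and consider the identity $x_jX_j=sy-M_{(j)}x$. Pair it with $v$, using $|\pr vy|\le n\|v\|_r\|y\|_q\le n$. Also apply $H_j$ at scale $K$, using \eqref{eq:mono} and $|x|=|y|\le\sqrt n$. With $\eps'=\eps/K$, we find that the event
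\[
\cE_j=\big\{|\pr v{X_j}|\le2\eps',\ \ n|H_jX_j|^2\le16\big\}
\]
occurs. We shall prove, for every $K$ in \eqref{eq:levels}, that
\begin{equation}\label{eq:goal}
\frac1n\sum_j\P(\cE_j)\le C\eps'K^{-3/2}+Ce^{-cd}.
\end{equation}
Since $q<5/2$, the theorem follows from \eqref{eq:levels} and \eqref{eq:goal}.

\emph{Step 2: a joint small ball estimate.}
Let $\alpha_j=\|(n(H_j^2)_{ii})_i\|_{r/2}$. We claim that on $\cG_j$,
\begin{equation}\label{eq:joint}
\P_j(\cE_j)\le C\eps'e^{-c\alpha_j}+Ce^{-cd}.
\end{equation}
By \eqref{eq:fourier}, the left side is at most $C\,\E\chi_j(z)$, where $z=g_0v/\eps'+\sqrt nH_jg$. If $|g_0|,|g|\le2\sqrt n$, then $\|z\|_\infty\le e^{c_0d}$ and $|M_{(j)}^Tz|\le K|g|/\sqrt n\le4\sqrt n$. Proposition \ref{prop:decay} therefore bounds the left side by $C\,\E e^{-c\|z\|_r^2}+Ce^{-cd}$.

For fixed $g_0$, the function $g\mapsto\|z\|_r$ is $1$-Lipschitz. Jensen's inequality gives $\E_g\|z\|_r^2\ge(g_0/\eps')^2$. Shifting a centered Gaussian variable increases its absolute moments, so also $\E_g\|z\|_r^2\ge(\E_g\|z\|_r^r)^{2/r}\ge c\alpha_j$. Apply \eqref{eq:conc} and integrate in $g_0$ to get \eqref{eq:joint}.

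\emph{Step 3: comparison with the resolvent.}
Put $u=\E X_j$ and $Y=X_j-u$. We claim that on $\cG_j$,
\begin{equation}\label{eq:shift}
\P_j(\cE_j)\le C(\eps'+e^{-cd})\,\frac{N_j}{N_j+n|H_ju|^2}.
\end{equation}
If $n|H_ju|^2\le64N_j$, this follows from \eqref{eq:joint}. Otherwise $|H_jY|\ge|H_ju|/2$ on $\cE_j$, and so
\[
\P_j(\cE_j)\le\frac C{|H_ju|^2}\,\E_j\Big[|H_jY|^2e^{-\pr v{X_j}^2/(2\eps'^2)}\Big].
\]
Let $I$ be a uniformly random subset of $[n]$, and let $Y_I$ be $Y$ with the coordinates outside $I$ set to zero. Then $|H_jY|^2\le4\E_I|H_jY_I|^2$. For fixed $I$, apply \eqref{eq:fourier} and integrate first over the coordinates outside $I$. This gives
\[
\E_j\Big[|H_jY_I|^2e^{-\pr v{X_j}^2/(2\eps'^2)}\Big]\le\frac{R^2N_j}n\,\E_{g_0}\prod_{i\notin I}|\phi_{ij}(g_0v_i/\eps')| .
\]
The average of the product over $I$ is exactly $\chi_j(g_0v/\eps')$. By Proposition \ref{prop:decay}, its expectation is at most $C(\eps'+e^{-cd})$. This proves \eqref{eq:shift}.

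On the other hand, \eqref{eq:schur}, Jensen's inequality and $K^2/n\le4N_j$ give
\[
\E_j\sfb_j\ge\frac{cK^2}{N_j+n|H_ju|^2}.
\]
Thus, on $\cG_j$,
\begin{equation}\label{eq:compare}
\P_j(\cE_j)\le C(\eps'+e^{-cd})K^{-2}N_j\,\E_j\sfb_j .
\end{equation}

\emph{Step 4: three cases.}
The events $\cG_j^c$ contribute at most $e^{-cd}$ to \eqref{eq:goal}. For bounded $K$, \eqref{eq:goal} follows from \eqref{eq:joint}, so let $K$ be large. We distinguish three cases, each determined by $M_{(j)}$.

If $N_j\le K^{1/4}$, we use \eqref{eq:compare}. Since $N\le N_j$ and $\|\sfb\|_1=N$,
\[
\frac1n\sum_j\E\big[N_j\sfb_j;\ N_j\le K^{1/4}\big]\le K^{1/4}\,\E\big[N;\ N\le K^{1/4}\big]\le K^{1/2}.
\]
This gives the bound required in \eqref{eq:goal}.

If $\alpha_j\ge K^{1/8}$, the required bound follows directly from \eqref{eq:joint}.

Finally, suppose that $N_j>K^{1/4}$ and $\alpha_j<K^{1/8}$. Then $N\ge K^{1/4}/2\ge24$. By \eqref{eq:mono}, and by \eqref{eq:holder} applied to $(\sqrt{\sa_i})_i$, we have $\alpha_j\ge\|\sa\|_{r/2}\ge NU^{-\gamma}$. Hence $U\ge(K^{1/8}/2)^{48}$. By Lemma \ref{lem:wegner}, this case has probability at most $CK^{-2}+e^{-cd}$. Multiplying by the conditional bound \eqref{eq:joint} completes the proof of \eqref{eq:goal}.
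\end{proof}

\section{Estimates of the resolvent}\label{sec:resolvent}

From now on $A$ is as in Theorem \ref{thm:iid}, $n$ is large, and constants may depend on the law of $\xi$. Since $p/2\le\sigma^2\le p$, we may rescale $\xi$ by a factor in $[1,\sqrt2]$ so that $\sigma^2=p$ and $\E\xi^2\le2$. Then \eqref{eq:hyp} holds for some $R$ independent of $n$ and $p$. We assume that
\begin{equation}\label{eq:range}
d\ge\log n-2\log\log n .
\end{equation}

Fix $J$. In this section $\sa,\sfb,N,H_j$ refer to the matrix $M_{(J)}$ in place of $M$. Let $\sfb'$ be $\sfb$ with the coordinates in $J$ set to zero, so that $\|\sfb'\|_1=N-|J|$. Let $\cZ_J$ be the event that $M_{(J)}$ has no zero row, and no zero column outside $J$.

\begin{prop}\label{prop:local}
For every $c_*>0$ there are $c,C>0$ with the following property. Let $K_J$ be the least dyadic number such that, at all dyadic scales $K\ge K_J$,
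\begin{equation}\label{eq:local}
\|\sa\|_2+\|\sfb'\|_2\le CK,\qquad\|\sa\|_\infty+\|\sfb'\|_\infty\le Ke^{c_*d}.
\end{equation}
Then $\P(\cZ_J\cap\{K_J>K\})\le Ce^{-c\sqrt K}+e^{-cd}$ for all $K\ge1$.
\end{prop}

The proof uses three lemmas, in which $1\le K\le n$. We state them for columns. They also hold for rows, with $\sa$ and $\sfb$ exchanged. The proofs are the same, the only difference being that up to $k+1$ coordinates of a row are deterministic zeros.

\begin{lem}\label{lem:lower}
Let $n^{-1/4}\le\varrho\le1/2$. With probability at least $1-2^{-\sqrt K}$, fewer than $\varrho n$ of the $\sfb_j$ are smaller than $\varrho K^2/(160(N+K))$.
\end{lem}

\begin{proof}
Call $j$ bad if $\sfb_j$ is below this threshold. No element of $J$ is bad. Let $h=\lceil\sqrt K\rceil$, and choose distinct $j_1,j_1',\dots,j_h,j_h'\notin J$ uniformly at random. Let $H$ be the analogue of $T$ for the matrix in which these $2h$ columns are also set to zero. Then $\tr H^2+1\le N+5K$.

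Given the indices and the other columns, the vectors $Y_t=X_{j_t}-X_{j_t'}$ are independent and satisfy $n\E|HY_t|^2\le2(\tr H^2+1)$. The term $1$ accounts for the mean of $Y_t$ when the diagonal is erased. By \eqref{eq:mono}, $|H_{j_t}X_{j_t}|\le|HY_t|+\eta$. So if $j_t$ is bad, then \eqref{eq:schur} gives
\[
n|HY_t|^2>40(N+K)/\varrho\ge8(\tr H^2+1)/\varrho .
\]
By Markov's inequality, all the $j_t$ are bad with probability at most $(\varrho/4)^h$. On the other hand, if $\varrho n$ columns are bad, then a random choice makes all the $j_t$ bad with probability at least $(\varrho/2)^h$. Comparing the two bounds proves the lemma.
\end{proof}

\begin{lem}\label{lem:upper}
For $0<\kappa\le1/2$ there are $c_\kappa,C_\kappa>0$ such that the following holds with probability at least $1-\tau_K$, where $\tau_K=C_\kappa\exp(-c_\kappa\min(\sqrt K,d))$. If $\alpha:=\sa^*_{\lceil\kappa n\rceil}\ge\sqrt K$, then at most $\tau_Kn$ of the $\sfb'_j$ exceed $C_\kappa K^2/\alpha$.
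\end{lem}

\begin{proof}
Fix $j\notin J$, and let $\alpha'\ge\alpha$ be the same order statistic of the numbers $n(H_j^2)_{ii}$. Lemma \ref{lem:smallball} with $I=\{j\}$ and $u^2=n\min(1,d/\alpha')$ gives
\[
\E_je^{-u^2|H_jX_j|^2/2}\le Ce^{-c\kappa\min(\alpha',d)}.
\]
By \eqref{eq:schur}, $\sfb_j>C_\kappa K^2/\alpha'$ implies $u^2|H_jX_j|^2\le\min(\alpha',d)/C_\kappa$. For suitable constants it follows that $\P(\alpha\ge\sqrt K,\ \sfb_j>C_\kappa K^2/\alpha)\le\tau_K^2$. Apply Markov's inequality to the number of such $j$.
\end{proof}

The third lemma handles columns with very few nonzero entries. It is the only one needed specifically to reach the threshold.

\begin{lem}\label{lem:max}
Fix $0<\delta<1/10$, and let $d\le\log^2n$ and $K\ge n^{2\delta}$. The following holds with probability at least $1-n^{-c(\delta)}$. If at most $n^{1-\delta/4}$ of the $\sa_i$ are smaller than $Kn^{-\delta/2}$, then $\sfb_j\le Kn^\delta$ for every nonzero column $j$ of $M_{(J)}$.
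\end{lem}

\begin{proof}
Fix $j\notin J$. The hypothesis on $\sa$ implies the same for the numbers $n(H_j^2)_{ii}$. Condition on the other columns and assume this. Put $\lambda^2=n^{1+\delta}/K$. If $\sfb_j>Kn^\delta$, then $\lambda|H_jX_j|\le1$. Hence
\begin{equation}\label{eq:subtract}
\P_j(X_j\ne0,\ \sfb_j>Kn^\delta)\le e^{1/2}\Big(\E_je^{-\lambda^2|H_jX_j|^2/2}-\P(X_j=0)\Big).
\end{equation}
Let $I$ be the set of random coordinates of $X_j$, and put $p'=p/(1-p)$. For complex $|\zeta|\le1$ we have $|1-p+p\zeta|\le(1-p)\exp(p'\operatorname{Re}\zeta+p'^2/2)$. By \eqref{eq:fourier},
\[
\E_je^{-\lambda^2|H_jX_j|^2/2}\le\P(X_j=0)\,e^{np'^2}\,\E e^{\Phi(g)},\qquad\Phi(g)=p'\sum_{i\in I}\E_\xi\cos\big(\lambda\xi(H_jg)_i/\sqrt d\big).
\]
The squared Lipschitz constant of $\Phi$ is at most $8p\lambda^2\le8dn^{-\delta}$. By the hypothesis on the diagonal of $H_j^2$ and the assumption on $\xi$ near zero,
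\[
\E\Phi(g)=p'\sum_{i\in I}\E e^{-\lambda^2\xi^2(H_j^2)_{ii}/(2d)}\le2d\Big(n^{-\delta/4}+\E e^{-\xi^2n^{\delta/2}/(2d)}\Big)\le n^{-c}.
\]
Gaussian concentration gives $\E e^{\Phi(g)}\le1+n^{-c}$. Thus \eqref{eq:subtract} is at most $n^{-c}\,\P(X_j=0)$. By \eqref{eq:range}, $n\P(X_j=0)\le C\log^2n$, so a union bound over $j$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Choose the constants in the order
\[
C_1=320\,C_{1/2},\qquad\kappa=1/(8C_1),\qquad C_0=\max(2,\sqrt{8C_\kappa}).
\]
Let $\tau_K=Ce^{-c_1\min(\sqrt K,d)}$ be valid in Lemma \ref{lem:upper} for both $1/2$ and $\kappa$. We may assume that $c_*\le\min(c_1/8,1/2)$. Put $\delta=c_*/10$. For $t=2,3,\dots$, call the least dyadic number not smaller than $n^{t\delta}$ \emph{special}, provided that it is at most $n$. There are boundedly many special scales.

Let $K_1$ be dyadic and larger than a suitable constant. Assume that $\cZ_J$ holds. For rows and columns, and at all dyadic scales in $[K_1,n]$, assume also the conclusions of
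\begin{itemize}
\item Lemma \ref{lem:lower} with $\varrho=1/2$, and Lemma \ref{lem:upper} with $1/2$ and with $\kappa$;
\item Lemma \ref{lem:lower} with $\varrho=n^{-\delta/4}$, and Lemma \ref{lem:max}, at the special scales only, and only if $2n>e^{c_*d}$.
\end{itemize}
These conclusions fail with probability at most $Ce^{-c\sqrt{K_1}}+e^{-cd}$. We prove $N\le C_0K$ and \eqref{eq:local} by downward induction over dyadic $K\ge K_1$. Both are trivial for $K>n$. Suppose that they hold above $K$. By monotonicity, $N(K')\le2C_0K'$ for every dyadic $K'\ge K$.

\emph{Step 1: the maximum.}
If $2n\le e^{c_*d}$, the second bound in \eqref{eq:local} is trivial. Otherwise let $K'$ be the least special scale with $K'\ge K$, so that $K'\le2n^{2\delta}K$. Lemma \ref{lem:lower} verifies the hypothesis of Lemma \ref{lem:max} at scale $K'$. By monotonicity, all coordinates of $\sa(K)$ and $\sfb'(K)$ are at most $2n^{3\delta}K$. If there is no such $K'$, this holds because the coordinates are at most $n$. Since $e^{c_*d}\ge n^{5\delta}$, the second bound in \eqref{eq:local} follows.

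\emph{Step 2: the second moment.}
At each dyadic scale $K'\in[K,n]$, Lemma \ref{lem:lower} shows that more than half of the coordinates of $\sa$, and of $\sfb$, are at least
\[
\frac{K'^2}{320(N(K')+K')}\ge\sqrt{K'} .
\]
By Lemma \ref{lem:upper}, all but $\tau_{K'}n$ coordinates of $\sa(K')$, and of $\sfb'(K')$, are at most
\begin{equation}\label{eq:typical}
C_1\big(N(K')+K'\big)\le3C_0C_1K' .
\end{equation}
Using monotonicity in the scale and Step 1, we obtain at scale $K$
\[
\|\sa\|_2^2+\|\sfb'\|_2^2\le CK^2+C\sum_{\substack{K\le K'\le Ke^{c_*d}\\K'\text{ dyadic}}}K'^2\tau_{K'}\le CK^2 .
\]
This is the first bound in \eqref{eq:local}. By the Cauchy--Schwarz inequality, any $\tau_Kn$ coordinates contribute at most $CK\sqrt{\tau_K}\le K/2$ to $\|\sa\|_1$ or to $\|\sfb'\|_1$.

\emph{Step 3: closing the induction.}
Suppose that $N>C_0K$. By \eqref{eq:typical} and Step 2, the coordinates of $\sa$ not exceeding $2C_1N$ contribute at least $N/2$ to $\|\sa\|_1$. Hence at least $\kappa n$ of them are at least $N/4\ge\sqrt K$. Lemma \ref{lem:upper} and Step 2 give
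\[
N=\|\sfb'\|_1+|J|\le4C_\kappa K^2/N+K/2+k\le4C_\kappa K^2/N+N/2 .
\]
This contradicts the choice of $C_0$.
\end{proof}

\section{Proof of Theorem \ref{thm:iid}}\label{sec:iid}

If \eqref{eq:range} fails, then independence of the rows gives
\[
\P(\cZ)\le\exp(-n(1-p)^n)\le n^{-1}\le e^{-d},
\]
and both assertions follow. So we keep the setting of Section \ref{sec:resolvent}, and write $s=\smin(M)$.

Apply Proposition \ref{prop:local} with $c_*=c_0$, and put $\cF_J=\cZ_J\cap\{K_J\le d^2\}$. The events $\cZ$ and $\cZ_J$ can differ only if a column in $J$ vanishes, or if a nonzero row is supported in $J$. Hence, for each fixed $t$,
\begin{equation}\label{eq:events}
\P(\cZ\triangle\cZ_J)\le Cde^{-d},\qquad\P\big(\cZ\setminus(\cF_J\cap\cG_J)\big)\le e^{-cd},\qquad\E[K_J^t;\cF_J]\le C_t .
\end{equation}

Let $|J|=k\ge1$. Choose an $n\times k$ matrix $W=W(M_{(J)})$ with orthonormal columns in $\ker M_{(J)}^T$, and define
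\[
\Gamma=\sqrt n\,W^TM_J,\qquad\mathbf m=\sqrt p\,(\E\xi)\,W^T\mathbf 1 .
\]
Given $M_{(J)}$, the columns $\gamma_j$ of the $k\times k$ matrix $\Gamma$ are independent. Let $\psi_j$ be their conditional characteristic functions.

\begin{lem}\label{lem:gamma}
{\rm(a)} On $\cF_J\cap\cG_J$,
\[
|\psi_j(\omega)|\le Ce^{-c|\omega|^2/K_J^2}+e^{-cd}\qquad\text{for }|\omega|\le e^{c_0d/4}.
\]
Consequently, $\P(|\pr\omega{\gamma_j}|\le t\mid M_{(J)})\le CK_Jt$ for all unit vectors $\omega$ and all $t\ge e^{-cd}$.

\noindent
{\rm(b)} Fix $K$. Uniformly on $\{K_J\le K\}$, the conditional law of $\gamma_j-\mathbf m$ converges to the standard Gaussian law on $\R^k$ as $n\to\infty$.
\end{lem}

\begin{proof}
The rows $w_i$ of $W$ satisfy $n|w_i|^2\le\sa_i$, where $\sa$ refers to $M_{(J)}$ at scale $K_J$. For $z=\sqrt nW\omega$, \eqref{eq:local} gives
\[
\|z\|_2=|\omega|,\qquad\|z\|_4^2\le CK_J|\omega|^2,\qquad\|z\|_\infty\le de^{c_0d/2}|\omega|\quad\text{on }\cF_J.
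\]
Thus $\|z\|_r\ge\|z\|_1\ge\|z\|_2^3/\|z\|_4^2\ge c|\omega|/K_J$. Part (a) follows from Proposition \ref{prop:decay} and \eqref{eq:fourier}.

For (b), note that $\sum_i|w_i|^4\le CK^2/n$. An erased diagonal entry changes $\gamma_j$ by a vector of second moment at most $2|w_j|^2=o(1)$, so we may assume that the diagonal is present. Then $\gamma_j-\mathbf m=\sum_i\zeta_iw_i$, where the $\zeta_i$ are i.i.d.\ with mean zero and variance one, and $\sum_iw_iw_i^T=I$. For $u,t>0$,
\[
\sum_i|w_i|^2\,\E\big[\zeta_1^2;|w_i||\zeta_1|>u\big]\le k\,\E\big[\zeta_1^2;|\zeta_1|>t/\sqrt p\big]+\frac{Ct^2K^2}{u^2d}.
\]
The first term tends to zero as $t\to\infty$, uniformly in $p$, because $\E\xi^2<\infty$. Since $d\to\infty$, Lindeberg's condition holds.
\end{proof}

Choose $x,y$ with $\|x\|_2=\|y\|_2=1$, $Mx=sy$ and $M^Ty=sx$. Since $\Gamma x_J=\sqrt n\,sW^Ty$, we have
\begin{equation}\label{eq:gammax}
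|\Gamma x_J|\le ns .
\end{equation}
The next lemma gives part (i) with a worse constant, and with an additional weight that will let us sharpen it.

\begin{lem}\label{lem:weighted}
Let $\Delta=\max(\|x\|_4^4,\|y\|_4^4)$. For $0\le\eps\le1$,
\[
\E\big[\Delta;\ \cF_\emptyset\cap\{s\le\eps/n\}\big]\le C\eps+e^{-cd}.
\]
\end{lem}

\begin{proof}
We may assume that $\eps\ge e^{-cd}$. By transposition it suffices to treat the event $\Delta=\|y\|_4^4$. If $s\le1/n$, then $y_i^2\le2\sa_i$ at every scale, where $\sa$ refers to $M$. Setting a column to zero only increases $\sa$. Hence $\Delta\le CK_{\{j\}}^2$ for every $j$, and $\Delta\le Cd^4$ on $\cF_\emptyset$.

By the Paley--Zygmund inequality, at least $n/(2\Delta)$ coordinates satisfy $|x_j|\ge1/2$. For each of them, \eqref{eq:gammax} shows that the scalar $\gamma_j$ associated with $J=\{j\}$ has modulus at most $2\eps$. Therefore
\[
\Delta\le\frac2n\sum_j\Delta^2\,\mathbf 1\{|\gamma_j|\le2\eps\}.
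\]
By Lemma \ref{lem:gamma}(a) and \eqref{eq:events}, each summand has expectation at most $C\eps\,\E[K_{\{j\}}^5;\cF_{\{j\}}]+Cd^8e^{-cd}$ on the event under consideration. The lemma follows.
\end{proof}

In the rest of the paper, $J$ is a uniformly random $k$-subset of $[n]$, independent of $M$. We use the theorem of Banks, Kulkarni, Mukherjee and Srivastava \cite{BKMS} that, for every real $k\times k$ matrix $D$,
\begin{equation}\label{eq:SST}
\P\big(\smin(D+\Gamma_0)\le t\big)\le\sqrt k\,t .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:iid}(i)]
Let $\delta$ be small. It suffices to obtain the coefficient $1+O(\delta)$ for $e^{-c'd}\le\eps\le1$, where $c'>0$ may depend on $\delta$.

\emph{Step 1: reduction to $\Gamma$.}
Given $M$, Chebyshev's inequality bounds the probability that $|x_J|^2<(1-\delta)k$ by $\Delta/(\delta^2k)$. Fix $k=\lceil\delta^{-3}\rceil$ and put $t=\eps/\sqrt{(1-\delta)k}$. By \eqref{eq:events}, \eqref{eq:gammax} and Lemma \ref{lem:weighted}, whose constants do not depend on $k$,
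\begin{equation}\label{eq:reduce}
\P(\cZ\cap\{s\le\eps/n\})\le\P\big(\cF_J\cap\cG_J\cap\{\smin(\Gamma)\le t\}\big)+O(\delta\eps)+e^{-cd}.
\end{equation}
If a $k\times k$ matrix has smallest singular value at most $t$, then one of its columns is within $\sqrt k\,t$ of the span of the others. By Lemma \ref{lem:gamma}(a), the conditional probability of $\smin(\Gamma)\le t$ is thus at most $C_kK_Jt$ on $\cF_J\cap\cG_J$. By \eqref{eq:events}, we can fix $K$ so that the event $K_J>K$ contributes at most $\delta\eps$ to \eqref{eq:reduce}. From now on we condition on $M_{(J)}$, with $\cF_J\cap\cG_J\cap\{K_J\le K\}$ in force.

\emph{Step 2: smoothing.}
Let $h=\delta^2t/k$, $t'=(1+\delta)t$ and $\widetilde\Gamma=\Gamma+h\Gamma_0$, with $\Gamma_0$ independent. Since $\P(h\|\Gamma_0\|>\delta t)\le\delta$,
\begin{equation}\label{eq:smooth}
(1-\delta)\,\P(\smin(\Gamma)\le t)\le\P(\smin(\widetilde\Gamma)\le t').
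\end{equation}
Let $\rho_j$ be the density of the $j$-th column of $\widetilde\Gamma$, and let $\varphi$ be the density of $N(\mathbf m,(1+h^2)I)$. By Fourier inversion,
\[
\sup|\rho_j-\varphi|\le\int_{\R^k}\big|\psi_j(\omega)-e^{\ii\pr{\mathbf m}\omega-|\omega|^2/2}\big|\,e^{-h^2|\omega|^2/2}\,d\omega=o(1).
\]
Indeed, Lemma \ref{lem:gamma}(b) handles bounded $\omega$, and Lemma \ref{lem:gamma}(a) handles the remaining $|\omega|\le e^{c_0d/4}$. The error $Ce^{-cd}h^{-k}$ and the integral over larger $\omega$ are $o(1)$ if $c'$ is small in terms of $k$. In the same way, the one-dimensional marginal densities of $\rho_j$ and $\varphi$ differ by $o(1)$, uniformly in the direction.

Now $|\rho_j-\varphi|=2(\varphi-\rho_j)_++(\rho_j-\varphi)$, and $(\varphi-\rho_j)_+\le\min(\varphi,o(1))$. It follows that, uniformly over slabs $S$ of width $w$,
\begin{equation}\label{eq:slab}
\int_{\R^k}|\rho_j-\varphi|=o(1),\qquad\int_S|\rho_j-\varphi|=o(w),\qquad\int_S(\rho_j+\varphi)\le Cw .
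\end{equation}

\emph{Step 3: comparison with a Gaussian matrix.}
The density of $\widetilde\Gamma$ differs from $\varphi^{\otimes k}$ by at most
\[
\sum_l|\rho_l-\varphi|\prod_{i\ne l}(\rho_i+\varphi),
\]
where each factor is evaluated at its own column. The set $\{\smin\le t'\}$ is covered by $k$ sets. In the $j$-th of them, column $j$ lies in a slab of width $2\sqrt k\,t'$ determined by the other columns. Integrate over column $j$ first and use \eqref{eq:slab}. Each pair $(j,l)$ then contributes $o(t)$. By \eqref{eq:SST},
\[
\P(\smin(\widetilde\Gamma)\le t')\le\sqrt k\,t'+o(t)=(1+O(\delta))\eps .
\]
Together with \eqref{eq:reduce} and \eqref{eq:smooth}, this proves (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iid}(ii)]
It suffices to consider an arbitrary sequence $p=p_n$ and to pass to subsequences. If $d-\log n\to-\infty$, both terms in (ii) tend to zero. So assume that $d\ge\log n-O(1)$. The factorial moments of the number of zero rows and columns give the usual Poisson approximation
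\[
\P(\cZ)=\exp(-2ne^{-d})+o(1).
\]
It remains to show that the law of $ns$ conditioned on $\cZ$ converges to the continuous law in \eqref{eq:edelman}. By (i), conditionally on $\cZ$, the matrix $M$ is invertible with probability $1-o(1)$ and $1/(ns)$ is tight.

\emph{Step 1: sampling the inverse.}
Let $G=M^{-1}$, and let $G^J$ consist of its rows in $J$. The identity $W^TMG=W^T$ reads $\Gamma G^J=\sqrt n\,W^T$. Hence $\|G^J\|=\sqrt n/\smin(\Gamma)$.

Let $K$ be dyadic, and assume that $K_\emptyset\le K$. Write $G=G_1+G_2$, where $G_1$ is the part of the singular value decomposition corresponding to $s_l\le K/n$. By \eqref{eq:local}, at most $CK'$ singular values are below $K'/n$, for each dyadic $K'\ge K$. So $\|G_2\|_{\HS}^2\le Cn^2/K$, and
\[
\E_J\,\frac nk\|G_2^J\|_{\HS}^2\le\frac{Cn^2}K .
\]
Let $v_j$ be the rows of the matrix whose columns are the unit right singular vectors of $M$ with $s_l\le K/n$. Then $\sum_jv_jv_j^T=I$ and $n|v_j|^2\le2\sfb_j$. Therefore
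\[
\E_J\Big\|\frac nk\sum_{j\in J}v_jv_j^T-I\Big\|_{\HS}^2\le\frac{4\|\sfb\|_2^2}k\le\frac{CK^2}k .
\]
These constants do not depend on $k$. Take $K$ of order $k^{1/4}$. Then $\sqrt{n/k}\,\|G_1^J\|$ equals $\|G_1\|$ up to a factor tending to one in probability, while $G_2$ contributes $o(n)$ to both $\|G\|$ and $\sqrt{n/k}\,\|G^J\|$. By Proposition \ref{prop:local}, conditionally on $\cZ$,
\begin{equation}\label{eq:sample}
\frac1{ns}-\frac1{\sqrt k\,\smin(\Gamma)}\to0\quad\text{in probability, as $n\to\infty$ and then $k\to\infty$.}
\end{equation}

\emph{Step 2: the law of $\smin(\Gamma)$.}
By \eqref{eq:events}, we may replace $\cZ$ by $\cZ_J$, which is determined by $M_{(J)}$. On this event $K_J$ is tight for fixed $k$. The function $\smin$ is $1$-Lipschitz. So Lemma \ref{lem:gamma}(b) allows us to replace $\Gamma$ by $\Gamma_0+\mathbf m\mathbf 1^T$ as $n\to\infty$, whatever the size of $\mathbf m$.

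Multiplying on the right by an orthogonal matrix, we may assume that only the first column $\gamma_1$ is shifted. The last $k-1$ rows of the inverse have the same norm as the inverse of the matrix obtained by projecting the other columns onto $\gamma_1^\perp$. This is a standard Gaussian matrix of order $k-1$. The first row of the inverse has norm $1/\mathrm{dist}(\gamma_1,\mathrm{span}(\gamma_2,\dots,\gamma_k))$, and this distance is at most $u$ with probability at most $u$. After division by $\sqrt k$, the first row is therefore negligible. Consequently $\sqrt k\,\smin(\Gamma_0+\mathbf m\mathbf 1^T)$ converges to the law \eqref{eq:edelman} as $k\to\infty$, uniformly in $\mathbf m$. With \eqref{eq:sample}, this proves (ii).
\end{proof}

\end{document}
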